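\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newcommand{\SLZ}{\operatorname{SL}(2,\Z)}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}

\begin{document}
\title[Orbits of origamis with many squares]{Orbits of origamis with many squares and the Delecroix--Leli\`evre conjecture}
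\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $\SLZ$-orbits of primitive square-tiled surfaces with sufficiently many squares, outside finitely many proper orbit closures, in a large class of components of strata of genus $g\geq3$. The class includes every connected stratum other than the principal one and every odd component. In these components there are exactly two such orbits for each large number of squares. As an application, we prove the Delecroix--Leli\`evre conjecture on $\cH(4)$ for all but finitely many numbers of squares. The main point is that the size of the algebraic hull of the Kontsevich--Zorich cocycle limits the common divisors of the circumferences of cylinders in certain cusps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Square-tiled surfaces, or \emph{origamis}, are the finite covers of the square torus branched over one point. Their $\SLZ$-orbits give the arithmetic Teichm\"uller curves, and much of what one wants to know about an origami depends only on its orbit, for instance:
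\begin{itemize}
\item the conjugacy class of its Veech group,
\item its Siegel--Veech constants and Lyapunov exponents \cite{EKZ},
\item the action of its affine group on homology, which is the input of the simplicity criteria of A.~Eskin and C.~Matheus \cite{EMa} and of C.~Matheus, M.~M\"oller and J.-C.~Yoccoz \cite{MMY}.
\end{itemize}

The classification of these orbits is an old problem (see \cite{HMSZ}). It was solved in $\cH(2)$ by P.~Hubert and S.~Leli\`evre \cite{HL} and C.~McMullen \cite{Mc}, and in the Prym loci of $\cH(4)$ and $\cH(6)$ by E.~Lanneau and D.-M.~Nguyen \cite{LN,LN2}. E.~Duryev \cite{Du} treated many cases in $\cH(1,1)$. For the whole stratum $\cH(4)$, V.~Delecroix and S.~Leli\`evre conjectured that the known invariants are complete (see \cite{MMY} and also \cite{Zm}). This conjecture and its relatives serve as hypotheses in \cite{MMY}, \cite{Bo} and \cite{JM}. We know of no component of genus at least three in which even a bound on the number of orbits, independent of the number of squares, had been obtained.

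The classifications in \cite{HL,Mc,LN,LN2} describe the cusps of all Teichm\"uller curves in a locus and join them by explicit moves. In a larger stratum this is no longer practical. A direction chosen to be simple on one part of a surface decomposes the rest into cylinders of unknown circumferences, and the action of the corresponding parabolic element depends on the common divisors of all of them.

In this paper we classify the orbits of \emph{all} large primitive origamis, outside finitely many proper orbit closures, in a wide class of components (Theorem~\ref{t.main}). We use only one kind of cusp, which we call a \emph{necklace}: a direction in which homologous saddle connections cut the surface into cylinders and pieces of genus one. Necklaces are among the configurations of A.~Eskin, H.~Masur and A.~Zorich \cite{EMZ}. They persist under deformation, so an equidistributing Teichm\"uller curve has many of them, and their cylinders can be computed from the periods. Equidistribution says nothing directly about large primes. We show, however, that large common divisors would produce a polynomial relation of small height among the periods, and that such relations contradict the computation of the algebraic hull by A.~Eskin, S.~Filip and A.~Wright \cite{EFW}. This leaves enough freedom to remove the remaining common divisors by a sieve, and then to join any two orbits with the same invariants.

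Several ingredients are borrowed. The use of coprime circumferences to twist cylinders separately goes back to \cite{HL,Mc}. Playing flat subbundles over Teichm\"uller curves against the algebraic hull is the idea behind the finiteness theorems of \cite{EFW}. Bounding greatest common divisors by auxiliary functions is a familiar Diophantine device (compare \cite{BCZ}).

The paper is arranged as follows. Section~\ref{s.orbits} recalls the background and states the main theorem. Section~\ref{s.necklaces} introduces necklaces and reduces the theorem to two propositions. Section~\ref{s.gcd} contains the estimate on common divisors, and the two propositions are proved in Sections~\ref{s.exist} and~\ref{s.connect}.

\begin{remark}
The lower bound on the number of squares is ineffective. The method also needs a necklace containing a slit torus. For this reason it leaves out the principal strata, the hyperelliptic components other than $\cH^{hyp}(4)$, and the even components of even genus or with only double zeroes.
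\end{remark}

\section{Orbits of origamis}\label{s.orbits}

\subsection{Strata, periods and the Kontsevich--Zorich cocycle}
We refer to \cite{Zo} for general background and to \cite{KZ} for the components of strata.

Let $\cH$ be a component of $\cH(k_1,\dots,k_n)$, of genus $g\geq3$ and dimension $d=2g+n-1$. Let $\mu$ be the Masur--Veech probability measure on its unit area locus $\cH^{(1)}$. Write $S$ for the underlying surface, $\Sigma$ for the set of zeroes, and
$$V=H^1(S,\Sigma;\Z)\simeq H_1(S-\Sigma;\Z).$$
The intersection form $\langle\,,\rangle$ on $V$ has a radical $V_0$, and $V/V_0=H^1(S;\Z)$. The automorphisms of $V$ that preserve the form and fix $V_0$ pointwise form a connected algebraic group
$$\bG\simeq\Sp_{2g}\ltimes\Hom(V/V_0,V_0).$$
By Witt's theorem, over any field $\bG$ is transitive on tuples that are independent modulo $V_0$ and have given pairwise products.

The periods of a marked surface form a pair $x=(u,v)\in V_\R^2$, of \emph{area} $\langle u,v\rangle$, which spans the \emph{tautological plane}. A class $a\in H_1(S,\Sigma;\Z)$ has holonomy $x(a)=(u(a),v(a))$, and we write $a\times b=\det(x(a),x(b))$. This is a linear function of $u\wedge v$. A pair with coefficients in a ring $R$ is \emph{primitive} if the holonomies of the absolute classes generate $R^2$.

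We use the following results.
\begin{itemize}
\item[(E1)] Any sequence of closed $\SL$-orbits in $\cH^{(1)}$ has a subsequence whose invariant probability measures converge to the affine probability measure of an affine invariant submanifold containing all its terms \cite[Theorem~2.3]{EMM}.
\item[(E2)] Only finitely many affine invariant submanifolds of $\cH$ have rank at least two \cite[Theorem~1.5]{EFW}.
\item[(E3)] With the zeroes labelled, the algebraic hull of the Kontsevich--Zorich cocycle on $V_\R$, over the $\SL$-action on $(\cH^{(1)},\mu)$, is the stabilizer in $\bG$ of the tautological plane \cite[Theorem~1.2]{EFW}.
\item[(E4)] The Teichm\"uller flow $g_t$ is ergodic on every connected finite cover of $\cH^{(1)}$, by the usual Hopf argument (see \cite{Ma,Ve}). By Moore's theorem \cite{Zi}, so is $g_1$.
\end{itemize}
We let $\cE\subset\cH$ be the union of the proper affine invariant submanifolds of rank at least two. By (E2) it is a finite union.

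\subsection{Origamis and their types}
An origami is a surface with integer periods, and its area is its number $N$ of squares. It is \emph{primitive} if its pair of periods is, that is, if its covering of $\R^2/\Z^2$ does not factor through a larger torus. When there is a single zero, this is the same as being reduced in the sense of \cite{MMY}. We write $X\sim X'$ for origamis in the same $\SLZ$-orbit.

If $\cH$ is not hyperelliptic, the \emph{type} of a primitive origami records whether its monodromy group, generated by the horizontal and vertical permutations of the squares, is contained in the alternating group $A_N$.

If $\cH=\cH^{hyp}(4)$, the \emph{type} is the Hubert--Leli\`evre--Kani (HLK) invariant: the unordered triple counting the Weierstrass points over the three non-zero $2$-torsion points of the torus. Its possible values are $(1,1,1)$, $(3,1,1)$, $(3,3,1)$, $(5,1,1)$ for odd $N$, and $(2,2,0)$, $(4,2,0)$, $(2,2,2)$ for even $N$.

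In both cases the type is constant on $\SLZ$-orbits.

\subsection{The classification theorem}

\begin{theorem}\label{t.main}
Let $g\geq3$, and let $\cH$ be one of the following:
\begin{itemize}
\item[(a)] the non-hyperelliptic component of a stratum with a zero of odd order, other than the principal stratum;
\item[(b)] a component $\cH^{odd}(k_1,\dots,k_n)$;
\item[(c)] a component $\cH^{even}(k_1,\dots,k_n)$ with $g$ odd and some $k_i\geq4$, or $\cH^{hyp}(4)$.
\end{itemize}
There is $N_0$ such that, for every $N\geq N_0$ and every possible type, the primitive $N$-square origamis of that type in $\cH-\cE$ form exactly one $\SLZ$-orbit.
\end{theorem}

In $\cH(4)$ the set $\cE$ is the Prym locus, by \cite{NW,ANW}, and the monodromy group of a reduced origami with $N\geq7$ squares is $A_N$ or $S_N$, by \cite{Zm}. We therefore obtain the following statement, which Delecroix and Leli\`evre conjectured for $N>8$.

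\begin{corollary}
For all large $N$, the reduced $N$-square origamis of $\cH^{odd}(4)$ outside the Prym locus form two $\SLZ$-orbits, with monodromy groups $A_N$ and $S_N$. Those of $\cH^{hyp}(4)$ form four orbits if $N$ is odd and three if $N$ is even, one for each value of the HLK invariant.
\end{corollary}

Together with \cite{LN}, this lists all but finitely many of the arithmetic Teichm\"uller curves in $\cH(4)$.

\section{Necklaces}\label{s.necklaces}

\subsection{Construction and monodromy}
Write $[a,b]$ for a positively oriented parallelogram with sides $a$ and $b$. A \emph{bead} is a surface of one of three kinds:
\begin{itemize}
\item a \emph{cylinder}: $[s,e]$ with its two $e$-sides identified;
\item a \emph{slit torus}: $[s,\delta]$ and $[r-s,\delta]$, joined in a ring along their $\delta$-sides, with the two $(r-s)$-sides identified;
\item a \emph{two-holed torus}: $[s,e]$ and $[r,e]$, joined in a ring along their $e$-sides, together with $[r,\delta-e]$, whose $(\delta-e)$-sides are identified with each other and whose $r$-sides are glued to those of $[r,e]$.
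\end{itemize}
Each bead has a free lower and a free upper $s$-side. A \emph{necklace} is a cyclic sequence of beads with the same $s$, each glued on top of the previous one. Cylinders and two-holed tori are called \emph{separators}, and we require at least one. The genus is one more than the number of tori.

The vectors $s$, $r_P$, $\delta_P$, $e_P$, as $P$ runs over the beads, are the holonomies of a basis of the homology relative to the vertices. We use the same letters for the classes. The classes $s,r_P,\delta_P$ are absolute. According to its kind, a bead has area
$$A_P=s\times e_P,\qquad A_P=r_P\times\delta_P\qquad\text{or}\qquad A_P=r_P\times\delta_P+s\times e_P.$$

The segments joining midpoints of opposite sides form simple closed curves, the \emph{cores}. Their union is a deformation retract of the complement of the vertices. Their intersection graph is a tree, with one central vertex and one leg for each bead, of length $1$, $2$ or $3$ according to its kind. Hence, when the vertices are the zeroes, the cores form a basis of $V$. When all the parallelograms are rectangles, the cores are waist curves of cylinders.

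Let $\phi$ be the quadratic form on $V/2V$ whose value on a simple closed curve is its turning number plus one \cite{Jo}. It equals $1$ on the cores.

\begin{lemma}
Every component in Theorem~\ref{t.main} contains a necklace with a slit torus whose vertices are the zeroes.
\end{lemma}

\begin{proof}
There is one vertex between any two consecutive separators. It receives the angle $4\pi$ from each slit torus between them, $\pi$ from an adjacent cylinder and $3\pi$ from an adjacent two-holed torus. Its order is thus $2f+t$, where $f$ counts these slit tori and $t\in\{0,1,2\}$ counts the sides on which it meets a two-holed torus.

In case (a), arrange the zeroes cyclically with those of odd order in consecutive pairs. Put a two-holed torus between the members of each pair, and cylinders in the other gaps. In case (b) use only cylinders as separators, and in case (c) only two-holed tori. In each case some $f$ is positive.

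In a hyperelliptic component the involution acts by $-1$ on $V$. On the rectangular necklace it therefore preserves each core, with two fixed points on it, and fixes every crossing of two cores. So a necklace with three or more beads is not in a hyperelliptic component. The only necklace above with two beads is that of case (c) in $\cH(4)$.

It remains to compute the Arf invariant of $\phi$ in cases (b) and (c). Each pair of cores $(r_P,\delta_P)$ contributes $1$. In case (b), the remaining symplectic plane is spanned by the core of a cylinder bead and by the sum of the central core and all the cores $\delta_P$. There $\phi$ takes the values $1$ and $g$, so the total is $(g-1)+g\equiv1$. In case (c), the remaining plane contains the sum of the two horizontal cores of a two-holed torus, on which $\phi=0$. The total is $g-1\equiv0$. The lemma now follows from \cite{KZ}.
\end{proof}

We fix such a necklace, and give the index $P=1$ to one of its slit tori. Let $\cU\subset V_\R^2$ be the set of periods for which all the parallelograms are positively oriented, and let $X(x)\in\cH$ be the surface with periods $x\in\cU$. The set $\cU$ is open, connected and $\operatorname{GL}^+(2,\R)$-invariant. We call a non-empty open invariant subset of $\cU$ a \emph{region}.

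The Dehn twists along the cores generate a subgroup $\Gamma\subset\bG(\Z)$ of the monodromy group of $\cH$. By W.~Janssen's theorems on vanishing lattices \cite[Theorems~2.5 and~3.8]{Ja}, $\Gamma$ contains the kernel of $\bG(\Z)\to\bG(\F_2)$. Moreover, if the tree contains the Dynkin diagram $E_6$, the image of $\Gamma$ in $\bG(\F_2)$ is the full stabilizer of $\phi$. This covers all our necklaces except that of $\cH^{hyp}(4)$, whose tree is a path with six vertices.

\begin{lemma}\label{l.types}
The type depends only on the periods modulo $2$. For even $M$, two primitive pairs modulo $M$ with the same area and type are equivalent under $\Gamma\times\SLZ$. Every possible type is that of a primitive pair modulo $2$.
\end{lemma}

\begin{proof}
Suppose first that $\cH$ is not hyperelliptic. For an origami, $v$ is dual to the union of the horizontal curves through the centres of the squares. Hence the horizontal permutation has sign $(-1)^{N+\phi(v)}$, and likewise the vertical one has sign $(-1)^{N+\phi(u)}$. The group $\SLZ$ permutes the three non-trivial pairs of signs transitively. All signs occur for both parities of $N$, because $\phi$ contains two orthogonal hyperbolic planes.

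Two primitive pairs modulo $2$ with the same area and the same values of $\phi$ are related by an element of $\bG(\F_2)$ preserving $\phi$. If $\phi$ vanishes on $V_0$, this is Witt's theorem on $V/V_0$ followed by a correction in $\Hom(V/V_0,V_0)$. Otherwise choose $z_0\in V_0$ with $\phi(z_0)=1$, and any $\gamma\in\bG(\F_2)$ carrying $(u,v)$ to the other pair. Then $\psi=\phi\circ\gamma-\phi$ is linear and vanishes on $u,v,V_0$, and $z\mapsto\gamma z+\psi(z)z_0$ does what is needed.

In $\cH^{hyp}(4)$, take for each of the seven regular Weierstrass points a loop through it and the zero that is reversed by the involution. Its class is well defined modulo $2$, and its holonomy is twice the position of the point in the torus. Evaluation on these loops sends the six cores to the consecutive pairs of points. It thus identifies $V/2V$ with the even subsets of a set of seven elements, on which $\Gamma$ acts through the full symmetric group. A pair of subsets, up to $\Gamma\times\SLZ$, is exactly an HLK triple, and the primitive pairs give the listed values.

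This settles $M=2$. Modulo an odd prime $\ell$, the group $\bG(\F_\ell)$ is transitive on primitive pairs of given area. Suppose that two pairs of equal area are $(u,v)$ and $(u,v)+\ell^i(a,b)$, where $i\geq1$ and $\ell$ is any prime. Then $\langle a,v\rangle\equiv\langle b,u\rangle \pmod \ell$, so some $Y$ in the Lie algebra of $\bG$ over $\F_\ell$ has $Yu=a$ and $Yv=b$. A lift of $1+\ell^iY$ makes the pairs agree modulo $\ell^{i+1}$. Thus two pairs that agree modulo $2$ are related by an element of $\bG(\Z/M)$ that is trivial modulo $2$. It lifts to $\bG(\Z)$, hence to $\Gamma$.
\end{proof}

A surface usually carries many necklaces. We call $\gamma\in\bG(\Z)$ a \emph{re-marking at} $x_0\in\cU$ if, for all $x$ in some region containing $x_0$, we have $\gamma x\in\cU$ and $X(\gamma x)\simeq X(x)$.

\begin{lemma}\label{l.remark}
For almost every $x_0\in\cU$, every $M$ and every $\gamma_0\in\Gamma$, the re-markings at $x_0$ congruent to $\gamma_0$ modulo $M$ are Zariski dense in $\bG$.
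\end{lemma}

\begin{proof}
We may assume that $M\geq3$. By (E4), almost every geodesic is dense in the finite cover defined by the monodromy modulo $M$. A return to a small ball of $X(\cU)$ gives $\gamma$ with $g_tX(x)\simeq X(\gamma g_tx)$ for $x$ near $x_0$, that is, $X(x)\simeq X(\gamma x)$. Choosing the sheet, we get $\gamma\equiv\gamma_0$. Such a $\gamma$ does not permute the zeroes, so it lies in $\bG(\Z)$. Applying this to $Mp$, we see that these re-markings map onto $\bG(\F_p)$ for all large primes $p$. They cannot then lie in a proper subvariety.
\end{proof}

\subsection{The cylinders of a necklace}
Let $x\in\cU$ be integral. After applying an element of $\SLZ$, we have $x(s)=(c,0)$, where $c$ is the greatest common divisor of the coordinates of $x(s)$. For each torus $P$ define $H_P$ by
$$cH_P=\gcd(s\times r_P,\ s\times\delta_P).$$
It generates the vertical periods of the closed curves in $P$. The horizontal cylinders are as follows.
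\begin{itemize}
\item A cylinder bead has circumference $c$ and height $A_P/c$.
\item A slit torus is a slit copy of $\R^2/\Lambda_P$, where $\Lambda_P$ is spanned by $x(r_P)$ and $x(\delta_P)$. It is one cylinder, of height $H_P$ and circumference $A_P/H_P$.
\item A two-holed torus has two boundary vertices, each with one incoming and one outgoing interior horizontal separatrix. If these join the two vertices, the bead is one cylinder of height $H_P$. Otherwise it is made of two cylinders, of circumferences $w$, $w-c$ and heights $h$, $h'$, where $h+h'=H_P$. The first case occurs when $cH_P$ divides $s\times e_P$. In the second, $ch\equiv s\times e_P\pmod{cH_P}$ and $A_P=hw+h'(w-c)$.
\end{itemize}
Thus each circumference $w$ in a torus $P$ satisfies
\begin{equation}\label{e.circ}
H_Pw=A_P+b\equiv r_P\times\delta_P\pmod{cH_P},\qquad |b|\leq cH_P,
\end{equation}
where $b=0$ for a single cylinder, and $b=h'c$ or $-hc$ for two.

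The origami is determined by these data and by the twist of each cylinder, taken modulo its circumference. The matrix $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ adds to each twist the corresponding height. Let $w_1$ be the circumference of the first torus, and $w_*$ the least common multiple of all the other circumferences. We define the \emph{defect}
$$D(x)=H_1\cdot\gcd(w_1,H_1w_*).$$

\begin{lemma}\label{l.torus}
Let $x,x'\in\cU$ be integral, with the same $A_1$, and differing only on $r_1$ and $\delta_1$. Suppose that for each prime $\ell$ one of the following holds:
\begin{itemize}
\item[(i)] $\Lambda_1\otimes\Z_\ell=\Lambda_1'\otimes\Z_\ell$;
\item[(ii)] $H_1$ and $H_1'$ have the same $\ell$-adic valuation, and $x'\equiv x$ modulo $D(x)\Z_\ell$.
\end{itemize}
Then $X(x)\sim X(x')$.
\end{lemma}

\begin{proof}
We have $H_1'=H_1$. So $\Lambda_1$ is spanned by $(w_1,0)$ and $(t,H_1)$, and $\Lambda_1'$ by $(w_1,0)$ and $(t',H_1)$. Put $D_0=\gcd(w_1,H_1w_*)$. In case (i), $t'\equiv t$ modulo $w_1\Z_\ell$. In case (ii), note that a vector $(y,aH_1)\in\Lambda_1$ has $y\equiv at\pmod{w_1}$. The values of $a$ for $r_1$ and $\delta_1$ are coprime, and $y$ and $a$ agree for $x$ and $x'$ modulo $D_0\Z_\ell$. Hence $t'\equiv t$ modulo $D_0\Z_\ell$. So $t'\equiv t\pmod{D_0}$. The powers of $T^{w_*}$ fix the other beads and add to $t$ any multiple of $D_0$.
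\end{proof}

\subsection{Good necklaces}
From now on $N$ tends to infinity along a sequence that converges in $\widehat\Z=\prod_\ell\Z_\ell$ to some $\nu$, and $\tau$ is a possible type for its parity. We put $L=2d^3$. At the primes up to $L$ we fix the periods once and for all.

\begin{lemma}\label{l.model}
There are powers of two $c$, $h_P$, $h'_P$ and, for each prime $\ell\leq L$, a primitive pair $x_\ell$ over $\Z_\ell$ of area $\nu$, with the following properties. The type of $x_2$ is $\tau$, and $x_\ell(s)=(c,0)$. For a slit torus,
$$x_\ell(r_P)=(w_P,0),\qquad x_\ell(\delta_P)=(*,h_P),\qquad w_P\neq0.$$
For a two-holed torus,
$$x_\ell(r_P)=(w_P-c,0),\qquad x_\ell(e_P)=(*,h_P),\qquad x_\ell(\delta_P)=(*,h_P+h_P'),$$
where $w_P$ and $w_P-c$ are units if $\ell$ is odd, and are not divisible by $4$ if $\ell=2$.
\end{lemma}

\begin{proof}
Take a pair modulo $2$ of type $\tau$ and area $\nu$. The $\Gamma$-orbit of a core spans $V$, so we may assume that $r_1$ has non-zero holonomy. Using $\SLZ$ and the twists along $r_P$ and $\delta_P$, we arrange that $v(s)=v(r_P)=0$ for all tori, and that $v(\delta_1)$ or $u(r_1)$ is odd.

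Lift the periods outside the first torus to $\Z_2$, with $c\in\{1,4\}$, $h_P,h_P'\in\{1,2\}$ and $w_P$ as required. The area $\nu$ prescribes $A_1$. We can make it non-zero by adding $4$ to another $w_P$, since there are $g-1\geq2$ tori. If $v(\delta_1)$ is odd, take $h_1=1$. Otherwise let $h_1$ be the largest power of $2$ dividing $A_1$. In both cases put $w_1=A_1/h_1$.

For odd $\ell$, choose the $w_P$ with $P\neq1$ so that $w_P(w_P-c)$ is a unit and the prescribed $A_1$ is non-zero, and again put $w_1=A_1/h_1$. The holonomies of $\delta_1$ and of another $r_P$ generate $\Z_\ell^2$.
\end{proof}

Let $M_0$ be a sufficiently high power of $\prod_{\ell\leq L}\ell$. The \emph{test pairs} are the following pairs of polynomials in $x$:
\begin{itemize}
\item the \emph{height pairs} $(s\times r_P,\ s\times\delta_P)$, for each torus $P$;
\item the \emph{area pairs} $(A_P+b,\ A_{P'}+b')$, for distinct tori $P,P'$. Here $b=0$ for a slit torus and $b\in\{h'_Pc,-h_Pc\}$ for a two-holed torus, and likewise for $b'$.
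\end{itemize}
There are at most $d^2/2$ of them. The two members of a pair are coprime polynomials. Over an algebraically closed field of any characteristic, each member is non-constant on the primitive pairs of a given area.

An integral point $x\in\cU$ is \emph{good} if it is congruent to $(x_\ell)_{\ell\leq L}$ modulo $M_0$ and no prime $\ell>L$ divides both members of a test pair at $x$.

\begin{lemma}\label{l.good}
If $x$ and $x'$ are good and $A_P(x)=A_P(x')$ for all beads $P$, then $X(x)\sim X(x')$.
\end{lemma}

\begin{proof}
By the congruence and the height pairs, $c$ and the heights of the cylinders in the tori are those of Lemma~\ref{l.model}, for both points. In particular, each two-holed torus has two cylinders. The areas then show that the two surfaces have the same heights and circumferences. The primitive vectors $x(s)/c$ and $x'(s)/c$ can be made horizontal by matrices congruent modulo $M_0/c$, after which $x\equiv x'\pmod{M_0/c}$.

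Write each circumference as $w=w^-w^+$, where $w^-$ contains the primes up to $L$. We claim that corresponding twists agree modulo $w^-$. For cylinder beads this is clear. For slit tori it follows as in Lemma~\ref{l.torus}, since $w^-$ is fixed by Lemma~\ref{l.model} and $M_0$ is large.

In a two-holed torus we have $w^-\leq2$. Rotating its three parallelograms about their centres gives an involution that exchanges the two vertices and acts by $-1$ on the homology of the bead. For each of its four fixed points, take a path from the lower to the upper vertex through that point, reversed by the involution. Its class is independent of $x$ and well defined modulo twice the closed curves of the bead. So its holonomy modulo $2\Z\times2H_P\Z$ is well defined, and it is the same for $x$ and $x'$. The fixed points lie on the middle curves of the two horizontal cylinders. Measuring twists by symmetric cross-cuts, the holonomy is $(t,h_P)$ in the wide cylinder and $(-t',-h_P')$ in the narrow one, where $t$ and $t'$ represent the twists. As $h_P\not\equiv-h'_P\pmod{2H_P}$, these holonomies determine the parity of the twist of a cylinder of even circumference. This proves the claim.

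The numbers $w^+$ are prime to the corresponding heights. They are pairwise coprime, by the area pairs and because the two circumferences in one bead differ by $c$. By the Chinese remainder theorem, a power of $T$ with exponent divisible by all the $w^-$ matches all the twists.
\end{proof}

\subsection{Plan of the proof}
Call a pair $\hat x$ over $\widehat\Z$ \emph{admissible} if it has area $\nu$, is congruent to $(x_\ell)_{\ell\leq L}$ modulo $M_0$, and no prime $\ell>L$ divides both members of a test pair at $\hat x$. Such a pair is primitive. Theorem~\ref{t.main} will follow from two propositions.

\begin{proposition}\label{p.exist}
Let $X_N\in\cH-\cE$ be primitive $N$-square origamis of type $\tau$. Let $\hat x$ be admissible, $M$ a multiple of $M_0$, and $\cU'$ a region. For large $N$ there is a good $x\in\cU'$ with $x\equiv\hat x\pmod M$ and $X(x)\sim X_N$.
\end{proposition}

\begin{proposition}\label{p.connect}
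One can choose $\hat x$, $M$ and $\cU'$ so that, for large $N$, all good points of area $N$ in $\cU'$ that are congruent to $\hat x$ modulo $M$ give origamis in one orbit. Moreover, for large $N$ there is a primitive $N$-square origami of type $\tau$ in $\cH-\cE$.
\end{proposition}

Both proofs use the following elementary sieve.

\begin{lemma}\label{l.sieve}
Fix $m$, $C$ and $\eta>0$. Consider at most $d^3/2$ pairs $(F,G)$ of polynomials in $\Z[j_1,\dots,j_m]$, each coprime over $\Q$, of degree at most $2$ in each variable and with coefficients bounded by $N^C$. Let $\mathcal P$ be a set of primes larger than $L$, none of which divides all the coefficients of both members of a pair. For large $N$ there is an integer point $j\in[0,N^\eta]^m$ at which no prime of $\mathcal P$ divides both members of a pair.
\end{lemma}

\begin{proof}
Regard the members of a pair as polynomials in $j_2,\dots,j_m$. Their coefficients have no common factor in $\Q[j_1]$, so the ideal they generate in $\Z[j_1]$ contains a non-zero integer of size $N^{O(1)}$. They can vanish simultaneously only modulo primes dividing this integer, and, for a prime in $\mathcal P$, at no more than two residues of $j_1$.

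Taking all the pairs together, $j_1$ must avoid at most $d^3\leq\ell/2$ classes modulo each of $k=O(\log N/\log\log N)$ primes $\ell$. By inclusion--exclusion, at least $2^{-k}N^\eta-O((1+d^3)^k)=N^{\eta-o(1)}$ values of $j_1$ do so. The common zero set of a pair has codimension at least two and boundedly many components, so all but $O(1)$ values of $j_1$ leave the pairs coprime. Fix such a value and continue with $j_2$.
\end{proof}

\section{Common divisors along Teichm\"uller curves}\label{s.gcd}

Let $X_N$ be as in Proposition~\ref{p.exist}, and let $\mu_N$ be the invariant probability measure on the closed orbit $\mathcal T_N=\SL\cdot X_N/\sqrt N$. In an affine invariant submanifold of rank one containing an origami, the absolute periods form a lattice whose covolume is a constant multiple of the area. So it contains $X_N$ for at most one $N$. Since $X_N\notin\cE$, (E1) gives $\mu_N\to\mu$. The same holds for lifts to a connected finite cover: a limit is invariant and projects to $\mu$, so by (E4) it is the lift of $\mu$.

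In the first two subsections we work in a finite cover with labelled zeroes and no orbifold points. For $y\in\mathcal T_N$, let $\omega=u\wedge v$, where $(u,v)$ are the periods of $\sqrt N\,y$. This is an integral bivector, flat along $\mathcal T_N$, of norm comparable to $N$ on compact sets.

\subsection{Relations of small height}
Let $R_k$ be the space of polynomials in $(u,v)$ that can be written as polynomials of degree at most $k$ in $u\wedge v$. Those with integer coefficients form a lattice in it. These spaces form a flat bundle, on which we fix a continuous norm.

\begin{lemma}\label{l.relation}
For every $k\geq1$ there is $\epsilon>0$ with the following property. The set of $y\in\mathcal T_N$ at which some non-zero integral $\Phi\in R_k$ has $\|\Phi\|\leq N^\epsilon$ and $\Phi(\omega)=0$ has $\mu_N$-measure tending to $0$.
\end{lemma}

\begin{proof}
The integral $\Phi$ with $\Phi(\omega)=0$ form a lattice of rank $m=\dim R_k-1$, flat along $\mathcal T_N$. Let $N^{\beta_1}\leq\dots\leq N^{\beta_m}$ be its successive minima. On compact sets its covolume is comparable to $N^k$, so $\sum\beta_i=k+o(1)$ and $\beta_1\geq-o(1)$.

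Suppose that the conclusion fails for a small $\epsilon<k/m$. Along a subsequence the laws of $(y,\beta)$ converge, and for some $i<m$ the limit gives positive mass to the open set
$$\Omega=\{\beta_i<2\epsilon,\ \beta_i<\beta_{i+1}\}.$$
On a compact subset of $\Omega$ and for large $N$, let $W(y)$ be the span of the first $i$ minimal vectors. Because of the gap, $W$ is equivariant under any fixed element of $\SL$. It has an integral Pl\"ucker vector $w\in E=\bigwedge^iR_k$ with $\|w\|\ll N^{2i\epsilon}$.

Let $\Theta$ be the tautological plane at $y$, and $\bH_y$ its stabilizer in $\bG(\R)$. Thus
$$\bH_y\simeq\operatorname{SL}(\Theta)\times\big(\Sp(\Theta^\perp/V_0)\ltimes\Hom(\Theta^\perp/V_0,V_0)\big).$$
This group is perfect and is generated by unipotent one-parameter subgroups.

We claim that $\bH_y$ does not fix $w$ if $\epsilon$ is small. Otherwise the Lie algebra $\mathfrak s$ of the stabilizer of $w$ in $\bG$ contains that of $\bH_y$. Its image in $\mathfrak{sp}_{2g}$ is then either everything or the maximal subalgebra $\mathfrak{sl}_2\oplus\mathfrak{sp}_{2g-2}$.

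In the first case, $\mathfrak s\cap\Hom(V/V_0,V_0)$ is an $\mathfrak{sp}_{2g}$-submodule containing $\Hom(\Theta^\perp/V_0,V_0)$, so $\mathfrak s$ is the whole Lie algebra of $\bG$. Then every $\Phi\in W$ vanishes on the $\bG$-orbit of the periods, and is therefore divisible by $\langle u,v\rangle-N$. If $\Phi$ is integral and non-zero, its part of lowest degree is a non-zero multiple of $N$. This contradicts $\beta_1<2\epsilon$.

In the second case, the commutant of the image is spanned by the identity and the projection of $(V/V_0)_\R$ onto $\Theta$. Since $\mathfrak s$ is defined by integral linear equations of size $O(\|w\|)$, this projection has denominator at most $\|w\|^{O(1)}$, up to a constant factor. But it is
$$z\mapsto\big(\langle z,v\rangle u-\langle z,u\rangle v\big)/N,$$
whose denominator is exactly $N$ by primitivity. This proves the claim.

Let $E^0_y\subset E_y$ be the space of vectors fixed by $\bH_y$. It is a continuous $\SL$-invariant subbundle, and by the claim $w$ defines a point of $\mathbb P(E/E^0)$. Take a further limit of the laws of $(y,\beta,[w])$ over $\Omega$. A fixed element of $\SL$ changes $\beta$ by $o(1)$ and moves $[w]$ equivariantly. We thus get a non-zero invariant measure on $\mathbb P(E/E^0)$. By ergodicity it projects to a multiple of $\mu$, so its conditional measures form an equivariant family.

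A real algebraic group acts on the probability measures of a projective space with locally closed orbits and algebraic stabilizers \cite[\S3.2]{Zi}. By the cocycle reduction lemma \cite[Lemma~5.2.11]{Zi}, the algebraic hull therefore preserves a probability measure on $\mathbb P(E/E^0)$. By (E3), the hull is $\bH_y$. A measure on projective space that is invariant under a unipotent one-parameter group is carried by its fixed vectors, by Poincar\'e recurrence. So $\bH_y$ fixes the class in $E/E^0$ of some $z\notin E^0$. Then $h\mapsto hz-z$ is a homomorphism from a perfect group to $E^0$. It is trivial, so $z\in E^0$, a contradiction.
\end{proof}

\subsection{A bound on greatest common divisors}
Let $O$ be a small ball in the unit area locus of $\cU$. We identify it with an open set of our cover, over which $V$ is trivialized.

\begin{lemma}\label{l.gcd}
Let $F=a\times a'$, where $a,a'$ are independent absolute classes. Let $G$ be an integral linear form in $\omega$ that is not proportional to $F$. For every $\epsilon>0$ there is $\epsilon_1>0$ such that the following set $B_N$ has $\mu_N(B_N)\to0$: the set of $y\in\mathcal T_N\cap O$ at which $F(\omega)$ and $G(\omega)+b$ have a common divisor larger than $N^\epsilon$, for some integer $|b|\leq N^{\epsilon_1}$.
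\end{lemma}

\begin{proof}
Let $E_F$ be the rational span of the $\Sp_{2g}$-orbit of $F$, and $K_0$ its dimension. It contains all forms in the absolute part of $\omega$ that vanish on the invariant bivector. Modulo any prime, that bivector has rank $2g$, while the absolute part of $\omega$ has rank $2$. Hence the values at $\omega$ of the integral forms in $E_F$ have no common prime factor.

Fix a large integer $K$, depending only on $\epsilon$, $F$ and $G$, and suppose that $\mu_N(B_N)\geq\eta>0$ along a subsequence. When $g_iy\in\overline O$, let $F_i$ and $G_i$ be the forms at $y$ obtained from $F$ and $G$ by parallel transport.

\emph{Many bad times in general position.} For a large prime $p$, a proportion $O(1/p)$ of the forms $F\circ\gamma$, $\gamma\in\Sp_{2g}(\F_p)$, lie in any given hyperplane of $E_F$ modulo $p$. Fix $p$ large in terms of $K$ and $\eta$, and apply (E4) and Birkhoff's theorem to the cover of level $p$. We obtain an integer $I$ and a relatively compact open set $Y$, with $\mu(Y)>1-\eta/4$, such that for $y\in Y$ every proper rational subspace of $E_F$ contains $F_i$ for fewer than $2^{-K-1}\eta I$ of the indices $1\leq i\leq I$ with $g_iy\in\overline O$.

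By invariance of $\mu_N$, the points $y$ with $g_iy\in B_N$ for at least $\eta I/2$ of these indices have measure at least $\eta/2$. Those lying in $Y$ have measure at least $\eta/4-o(1)$. For such a $y$, choose $K$ bad indices one at a time, keeping each new $F_i$ outside all the proper subspaces spanned by earlier ones. Then any $K_0$ of the chosen forms span $E_F$. Let $q_i>N^\epsilon$ be the common divisors of $F_i(\omega)$ and $G_i(\omega)+b_i$. The forms have bounded coefficients, so by the first paragraph any $K_0$ of the $q_i$ have a bounded greatest common divisor. Therefore
\begin{equation}\label{e.lcm}
N^{\epsilon K}\leq\prod q_i\ll\operatorname{lcm}(q_i)^{K_0}.
\end{equation}

\emph{An auxiliary polynomial.} The equations $F=G=0$ define a subvariety of codimension two in the cone of decomposable bivectors. Comparing leading terms, we see that
$$F_iR_{k-1}+(G_i+b_i)R_{k-1}$$
has codimension $O(k^{-2}\dim R_k)$ in $R_k$, with a constant depending only on $F$ and $G$. For some $k=O(\sqrt K)$ these $K$ subspaces have a common non-zero element. By Cramer's rule there are integral $\Phi\neq0$, $P_i$ and $Q_i$ with
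$$\Phi=P_iF_i+Q_i(G_i+b_i)\quad\text{for all chosen }i,\qquad\|\Phi\|\ll N^{C(K)\epsilon_1}.$$
Take $\epsilon_1$ so small that $C(K)\epsilon_1$ is less than $1$ and less than the exponent given by Lemma~\ref{l.relation} for $k$. Every $q_i$ divides $\Phi(\omega)$, and $|\Phi(\omega)|\ll N^{k+1}$. For $K$ large we have $\epsilon K>K_0(k+1)$, and \eqref{e.lcm} forces $\Phi(\omega)=0$. This holds on a set of measure at least $\eta/4-o(1)$, which contradicts Lemma~\ref{l.relation}.
\end{proof}

\subsection{Necklaces of small defect}

\begin{proposition}\label{p.defect}
Let $\epsilon>0$, let $\cU'$ be a region, and let $\bar x$ be a primitive pair of area $\nu$ and type $\tau$ modulo an even integer $M$. There is a compact set $\mathcal C\subset\cU'$ such that, for large $N$, some integral $x\in\sqrt N\,\mathcal C$ satisfies
$$X(x)\sim X_N,\qquad x\equiv\bar x\pmod M,\qquad D(x)\leq N^\epsilon.$$
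\end{proposition}

\begin{proof}
Choose $O$ with closure in $\cU'$. Apply Lemma~\ref{l.gcd} to the pairs $(A_1,A_P)$, for the tori $P\neq1$, with a small exponent $\epsilon'$. This gives some $\epsilon_1\leq\epsilon'$. Apply it again to the height pairs, with exponent $\epsilon_1$. Outside a subset of $O$ of measure $o(1)$, all the numbers $cH_P$ are at most $N^{\epsilon_1}$. By \eqref{e.circ}, the greatest common divisor of $w_1$ and any other circumference is then at most $N^{\epsilon'}$. So the defect is at most $N^{(d+2)\epsilon'}\leq N^\epsilon$.

Surfaces decorated with a pair modulo $M$ in the monodromy orbit of $\bar x$ form a connected finite cover of $\cH^{(1)}$. By Lemma~\ref{l.types}, some origami equivalent to $X_N$, rescaled and decorated with its own periods modulo $M$, lies in this cover. Its $\SL$-orbit consists of the points $hX/\sqrt N$, decorated with the periods of $X$. Here $X$ runs over an orbit of the principal congruence subgroup of level $M$, and $h$ is distributed according to Haar measure in a fixed fundamental domain of that subgroup.

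By equidistribution, the proportion of these points that lie in $O$ and carry the decoration $\bar x$ is bounded below. This remains so after we discard the exceptional set above and restrict $h$ to a large compact set. For a remaining point $y\in O$, take $x=\sqrt N\,h^{-1}y$.
\end{proof}

\section{Every orbit contains a good necklace}\label{s.exist}

We prove Proposition~\ref{p.exist} in three steps. A small defect lets us impose congruences modulo a small power of $N$. Suitable congruences give long polynomial families of equivalent origamis. Finally, we sieve in such a family.

\subsection{Changing the lattice of the slit torus}
Let $Z(x)$ be the matrix with rows $x(r_1)$ and $x(\delta_1)$, so that $\det Z(x)=A_1$.

\begin{lemma}\label{l.kloosterman}
Let $\mathcal C$ be a compact subset of a region $\cU'$. There is a compact set $\mathcal C'\subset\cU'$ such that the following holds for large $N$. Let $x\in\sqrt N\,\mathcal C$ be integral, and let $Q\leq N^{1/40}$ be a multiple of $M_0D(x)^2$. Let $Z_0$ be a matrix over $\widehat\Z$ of determinant $A_1$, equal to $Z(x)$ at all primes dividing $A_1$. Then there is an integral $x'\in\sqrt N\,\mathcal C'$, differing from $x$ only on $r_1$ and $\delta_1$, with $Z(x')\equiv Z_0\pmod Q$ and $X(x')\sim X(x)$.
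\end{lemma}

\begin{proof}
We look for a matrix $\left(\begin{smallmatrix}\alpha&\beta\\ \alpha'&\beta'\end{smallmatrix}\right)$ of determinant $A_1$. Confine $\alpha,\beta,\alpha'$ to intervals of length comparable to $\sqrt N$, close to the entries of $Z(x)$ and with $|\alpha|\gg\sqrt N$. If the intervals are short enough, $x'/\sqrt N$ stays in a compact subset of $\cU'$.

Denote the entries of $Z_0$ by $\alpha_0,\beta_0,\alpha_0',\beta_0'$. Their greatest common divisor divides $H_1$. After multiplying $Z_0$ on both sides by elementary matrices congruent to $1$ modulo $Q$, we may therefore assume that the part $f$ of $\alpha_0$ supported on the primes of $Q$ divides $Q^3$. By Lemma~\ref{l.sieve}, choose $\alpha\equiv\alpha_0\pmod{Q^4}$ in its interval so that $\rho=|\alpha|/f$ is prime to $A_1$. It is also prime to $Q$. If
\begin{equation}\label{e.hyperbola}
\beta\equiv\beta_0,\quad\alpha'\equiv\alpha_0'\pmod{Q^4},\qquad\beta\alpha'\equiv-A_1\pmod\rho,
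\end{equation}
then $\beta'=(A_1+\beta\alpha')/\alpha$ is an integer congruent to $\beta'_0$ modulo $Q$.

By Lemma~\ref{l.torus}, it remains to ensure that $H_1'=H_1$. This is automatic at the primes that divide $Q$ or do not divide $A_1$. At each other prime $\ell$, it suffices that $(\alpha,\beta)$ be independent of $x(s)/c$ modulo $\ell$. Since $\ell\nmid\alpha$, this excludes at most one class of $\beta$ modulo $\ell$.

We use a standard consequence of Weil's bound for Kloosterman sums (see \cite{Sh}). In two arithmetic progressions with $J,J'=O(\rho)$ terms and differences prime to $\rho$, the last congruence of \eqref{e.hyperbola} has
$$\frac{JJ'}{\rho}\prod_{\ell\mid\rho}\Big(1-\frac1\ell\Big)+O(\rho^{1/2+o(1)})$$
solutions. Here $J$ and $J'$ are comparable to $\sqrt N/Q^4$, and $\sqrt N/Q^3\ll\rho\ll\sqrt N$. Remove the excluded classes by inclusion--exclusion over the $N^{o(1)}$ squarefree divisors of $A_1$. The main term is at least $N^{1/2-o(1)}Q^{-8}\geq N^{3/10-o(1)}$, and the total error is $O(N^{1/4+o(1)})$. So a solution exists.
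\end{proof}

\subsection{Fractional twists}
Let $U(\lambda)\in\bG$ be the transvection that adds $\lambda\,x(r_1)$ to $x(\delta_1)$ and fixes the other basic periods. For a prime $p$, define a primitive pair $y_p$ over $\Z_p$ by
$$y_p(s)=(p,0),\qquad y_p(r_1)=0,\qquad y_p(\delta_1)=(0,1),$$
and by $y_p(r_P)=(1,0)$, $y_p(\delta_P)=(0,p)$ for the other tori. If $p\nmid\nu$, we set $y_p(\delta_P)=(0,\nu)$ for one of these instead. We choose the $y_p(e_P)$ so that the area is $\nu$.

\begin{lemma}\label{l.fractional}
Let $y\in\cU$ be integral, with $y\equiv y_p\pmod{p^2}$. Let $q$ be a power of $p$ dividing $y(r_1)$. If $\lambda\in(p^2/q)\Z$ and $U(\lambda)y\in\cU$, then $X(U(\lambda)y)\sim X(y)$.
\end{lemma}

\begin{proof}
Both $c$ and $cH_1$ have $p$-adic valuation $1$. For another torus, either $r_P\times\delta_P$ is prime to $p$, or it has valuation $1$ and $p^2$ divides $cH_P$. By \eqref{e.circ}, no circumference other than $w_1$ is divisible by $p^2$. Hence $p^2\nmid D(y)$. Since $U(\lambda)y\equiv y\pmod{p^2}$, condition (ii) of Lemma~\ref{l.torus} holds at $p$. At every other prime $\lambda$ is integral, and condition (i) holds.
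\end{proof}

\subsection{Proof of Proposition~\ref{p.exist}}
Choose $x_0\in\cU'$ as in Lemma~\ref{l.remark}. Put $m=\dim\bG$, and fix distinct large primes $p_1,\dots,p_m$ not dividing $M$.

\emph{Choice of the twists.} We choose re-markings $\gamma_1,\dots,\gamma_m$ at $x_0$ with the following properties, where $U_i(\lambda)=\gamma_i^{-1}U(\lambda)\gamma_i$:
\begin{itemize}
\item[(1)] no member of a test pair vanishes at $\gamma_i^{-1}y_{p_i}$ modulo $p_i$;
\item[(2)] modulo $p_i$, the linear form $z\mapsto(\gamma_iz)(r_1)$ on $V$ involves the coordinate $z(r_1)$ or $z(\delta_1)$;
\item[(3)] the map $\Pi(\lambda_1,\dots,\lambda_m)=U_m(\lambda_m)\cdots U_1(\lambda_1)$ to $\bG$ is dominant.
\end{itemize}
Conditions (1) and (2) exclude proper subvarieties of bounded degree. So they hold for some class in $\bG(\F_{p_i})$, and the re-markings in that class are Zariski dense. The conjugates of $U$ generate $\bG$. As long as the closure of a partial product is not $\bG$, we can therefore choose the next $\gamma_i$ so as to increase its dimension. This gives (3).

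Shrink $\cU'$ so that all the $\gamma_i$ are re-markings throughout it. For a test pair $(F,G)$, the polynomials $F(\Pi(\lambda)x)$ and $G(\Pi(\lambda)x)$ in $(\lambda,x)$ are coprime, because $(\lambda,x)\mapsto(\lambda,\Pi(\lambda)x)$ is an automorphism. They remain coprime as polynomials in $\lambda$ for all $x$ outside a proper $\operatorname{SL}_2$-invariant subvariety. That subvariety lies in the zero set of a non-zero polynomial in $u\wedge v$. Shrink $\cU'$ again so that the leading forms of these polynomials do not vanish on it. Coprimality then holds whenever $x/\sqrt N$ is in a compact subset of $\cU'$ and $N$ is large.

Replace the component of $\hat x$ at $p_i$ by $\gamma_i^{-1}y_{p_i}$. By (1), $\hat x$ is still admissible, and $A_1(\hat x)$ is prime to $p_i$. Multiply $M$ by $\prod p_i^2$ and by the finitely many other primes modulo which $\Pi$ is not dominant.

\emph{Imposing the congruences.} Fix $\eta>0$ with $2^{m+1}\eta<1/100$, and let $q_i$ be a power of $p_i$ comparable to $N^{2^{m+1-i}\eta}$. Proposition~\ref{p.defect} gives $x\equiv\hat x\pmod M$ with $X(x)\sim X_N$ and $D(x)\leq N^{1/200}$. In particular, $p_i^2$ divides $(\gamma_ix)(r_1)$.

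Over $\Z_{p_i}$, the vectors $x(r_1)$ and $x(\delta_1)$ form a basis. By (2), $(\gamma_ix)(r_1)=z+z'$, where $z$ is a primitive combination of these two vectors and $z'$ involves only the other periods. As $z\equiv-z'\pmod{p_i^2}$, some element of $\operatorname{SL}(2,\Z_{p_i})$ congruent to $1$ modulo $p_i^2$ sends $z$ to $-z'$. Define $Z_0$ at $p_i$ by applying this element to $x(r_1)$ and $x(\delta_1)$, and put $Z_0=Z(x)$ at all other primes.

Apply Lemma~\ref{l.kloosterman} with $Q=MD(x)^2\prod q_i$. We get $x'$, with $x'/\sqrt N$ in a fixed compact subset of $\cU'$, such that
$$X(x')\sim X_N,\qquad x'\equiv\hat x\pmod M,\qquad(\gamma_ix')(r_1)\equiv0\pmod{q_i}\quad\text{for all }i.$$

\emph{The sieve.} For $j\in\Z^m$, put
$$\lambda_i=j_iM\,\frac{q_{i+1}\cdots q_m}{q_i},\qquad x(j)=\Pi(\lambda)x'.$$
By induction on $i$, the factor $U_i(\lambda_i)$ changes the periods by an integer polynomial in $j$ whose coefficients are divisible by $Mq_{i+1}\cdots q_m$. It thus preserves the residue modulo $M$ and the divisibility needed for the later factors. For $0\leq j_i\leq N^\eta$ we have $\lambda_i\ll N^{-\eta}$, so all the partial products applied to $x'$ stay in $\cU'$. Lemma~\ref{l.fractional}, applied in the markings $\gamma_1,\dots,\gamma_m$ in turn, gives $X(x(j))\sim X_N$.

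The test pairs at $x(j)$ are coprime polynomials in $j$, of degree at most $2$ in each variable. Let $\ell\nmid M$ be prime. The $\lambda_i$ are unit multiples of the $j_i$ modulo $\ell$, and $x'$ is primitive. So $j\mapsto x(j)$ dominates the variety of primitive pairs of area $N$ over $\overline{\F}_\ell$, and no member of a test pair vanishes identically modulo $\ell$. Lemma~\ref{l.sieve} gives $j$ such that no prime $\ell\nmid M$ divides both members of a test pair. At the primes dividing $M$, the required conditions follow from $x(j)\equiv\hat x$. Thus $x(j)$ is good.\qed

\section{Connecting good necklaces}\label{s.connect}

We now hold the vertical periods $v$ fixed, so that the areas of the beads become linear functions of $u$.

\subsection{Choice of the vertical periods}
For a torus $P$, let $\pi_P:V\to V$ keep the values on $r_P$ and $\delta_P$ and set those on the rest of the basis to zero. Adding a multiple of $\pi_Pv$ to $u$ changes the area of no bead.

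Let $(F,G)$ be a test pair, with bilinear parts $F_0$ and $G_0$. We say that it is \emph{transverse to $\xi$ at $(u,v)$} if
$$F_0(\xi,v)\,G_0(u,v)-G_0(\xi,v)\,F_0(u,v)\neq0.$$
For the height pair of $P$ and $\xi=\pi_Pv$, this expression equals $-v(s)^2\,(r_P\times\delta_P)$. It is non-zero on $\cU$ whenever $v(s)\neq0$.

Choose $x_0$ as in Lemma~\ref{l.remark}, with $X(x_0)\notin\cE$ and with $x_0(s)$ not horizontal. Put $\gamma_1=1$. We claim that there are re-markings $\gamma_2,\dots,\gamma_{d-1}$ at $x_0$, congruent to $1$ modulo $M_0$, such that at $(u,v)=x_0$:
\begin{itemize}
\item[(A)] the vectors $\xi_i=\gamma_i^{-1}\pi_1\gamma_iv$, $1\leq i\leq d-1$, form a basis of $v^\perp$;
\item[(B)] for $i\geq2$, every test pair is transverse to $\gamma_i\xi_1$ at $(\gamma_iu,\gamma_iv)$.
\end{itemize}
By Zariski density, it is enough to check that the vectors $\gamma^{-1}\pi_1\gamma v$, $\gamma\in\bG(\R)$, span $v^\perp$, and that each condition in (B) holds for some $\gamma$. The vectors $u,v,\xi_1$ are independent modulo $V_0$, as one sees by restricting them to a second torus. The span in question contains the orbit of $\xi_1$ under the stabilizer of $v$, which is open in $v^\perp$ by Witt's theorem.

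For (B), the linear forms $F_0(\cdot,v')$ and $G_0(\cdot,v')$ are independent for generic $v'$. So a generic triple $(u',v',\xi')$ with $\langle\xi',v'\rangle=0$ is transverse, and is independent modulo $V_0$. Rescaling $u'$ and adding a multiple of $v'$ to $\xi'$ preserves transversality, and gives the triple the same products as $(u,v,\xi_1)$. Witt's theorem then provides $\gamma$.

These conditions are open and are unchanged when $u$ and $v$ are rescaled. By Lemma~\ref{l.sieve}, used with an auxiliary large parameter in place of $N$, we can therefore fix an \emph{integral} $v$ and a real $u_1$ with $\langle u_1,v\rangle=1$ such that:
\begin{itemize}
\item near $(u_1,v)$ the $\gamma_i$ are re-markings, the surfaces lie outside $\cE$, conditions (A) and (B) hold, and $v(s)\neq0$;
\item $v$ is congruent modulo $M_0$ to the second component of $(x_\ell)_{\ell\leq L}$;
\item for every $i$ and every torus $P$, no prime $\ell>L$ divides both $(\gamma_iv)(r_P)$ and $(\gamma_iv)(\delta_P)$.
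\end{itemize}

There is $\hat u$ such that, for $\hat x=(\hat u,v)$, all the $\gamma_i\hat x$ are admissible. At $\ell\leq L$, adjust the first component of $x_\ell$ by a multiple of $M_0$ to restore the area. This is possible because $v$ is primitive in $V/V_0$. At $\ell>L$, consider the affine hyperplane $\langle u,v\rangle=\nu$ over $\F_\ell$. In each marking, every $A_P$ with $P$ a torus, and at least one member of every height pair, is a non-zero linear form in $u$. It does not involve the coordinates $u(r_{P'}),u(\delta_{P'})$ of another torus, whereas the total area does. So it is not constant on the hyperplane. We thus have to avoid fewer than $L<\ell$ proper affine subspaces, which is possible, and we lift the resulting point to $\Z_\ell$.

The linear map $u\mapsto(A_P(u,v))_P$, with $P$ running over all beads, is onto over $\Q$. Choose $\Delta\geq1$ such that $\Delta$ times some right inverse of this map is integral, and such that the $\xi_i$ generate a lattice containing $\Delta(v^\perp\cap V)$. Let $M_1$ be a multiple of $M_0\Delta$ and of all the non-zero integers $F_0(\xi,v')$, $G_0(\xi,v')$ that occur in the transversality conditions above. Put $M=M_1\Delta^2$. Finally, let $\cU'$ be a small region containing $(u_1,v)$.

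\subsection{Proof of Proposition~\ref{p.connect}}
Suppose that a test pair is transverse to $\xi$ at $(u_1,v)$, in one of the cases above, and that $u/N$ is close to $u_1$. For large $N$, its members restrict to linearly independent affine functions on the line $u+M_1\Z\,\xi$. Their slopes have no common prime factor outside $M_1$. So the pair satisfies the hypotheses of Lemma~\ref{l.sieve} for the primes not dividing $M_1$. The primes dividing $M_1$ need no attention, because all the points below are congruent to $\hat x$ modulo $M_1$.

\emph{Moving to the fixed vertical periods.} Let $x\in\cU'$ be good, of area $N$, with $x\equiv\hat x\pmod M$. Take an integral $u'\equiv\hat u\pmod M$ at bounded distance from $Nu_1$. The differences $A_P(x)-A_P(u',v)$ are divisible by $M$, and they are small compared to $N$ because $\cU'$ is small. Using the right inverse, we obtain $u\equiv\hat u\pmod{M_1\Delta}$, with $u/N$ close to $u_1$, such that
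$$A_P(u,v)=A_P(x)\quad\text{for all }P.$$
Now add $M_1\Delta\sum_Pj_P\,\pi_Pv$ to $u$. The area pairs keep their values at the good point $x$, and each height pair is transverse to its own direction $\pi_Pv$. By Lemma~\ref{l.sieve}, with $\eta=1/2$, we can arrange that $(u,v)$ is good. Lemma~\ref{l.good} then gives $X(u,v)\sim X(x)$.

\emph{Joining two such points.} Let $x^*$ be a second good point as in the proposition, and let $u^*$ be obtained from it in the same way. Then $u^*-u\in M_1\Delta(v^\perp\cap V)$. Hence
$$u^*-u=\sum_{i=1}^{d-1}t_i\xi_i,$$
where the $t_i$ are multiples of $M_1$ and are small compared to $N$. For $j\in\Z$, consider the chain
$$u^{(0)}=u,\qquad u^{(i)}=u+jM_1\xi_1+\sum_{k=2}^it_k\xi_k\quad(1\leq i\leq d-1),\qquad u^{(d)}=u^*.$$
Its first and last steps are along $\xi_1$. For $2\leq i\leq d-1$, its $i$-th step is along $\xi_i$, and so preserves the areas of the beads in the marking $\gamma_i$. For $0\leq j\leq\sqrt N$, all the $u^{(i)}/N$ are close to $u_1$.

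We want both ends of each step to be good in the marking of that step. For the markings $\gamma_i$ with $i\geq2$, all the test pairs are transverse to the direction in which $j$ moves the chain, by (B). In the marking $\gamma_1$, the points $u^{(1)}$ and $u^{(d-1)}$ lie on the lines in direction $\xi_1$ through the good points $u$ and $u^*$. Along these lines the height pair of the first torus is transverse, and all the other test pairs are constant. There are at most $d^3$ pairs in all. The members are affine in $j$, so each pair excludes at most one class modulo a prime, and the proof of Lemma~\ref{l.sieve} applies unchanged. It gives a suitable $j$. By Lemma~\ref{l.good}, each step joins equivalent origamis. Thus $X(x)\sim X(x^*)$.

\emph{Existence.} For large $N$ there is an integral $u\equiv\hat u\pmod M$ at bounded distance from $Nu_1$ with $\langle u,v\rangle=N$. Apply the sieve of the first step to the height pairs alone. The resulting pair is primitive at every prime, has type $\tau$, and defines a surface outside $\cE$.\qed

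\subsection{End of the proof of Theorem~\ref{t.main}}
If the theorem fails, there are infinitely many $N$ for which the primitive $N$-square origamis of some possible type in $\cH-\cE$ form either no orbit or at least two. Pass to a subsequence along which $N$ converges in $\widehat\Z$ and the type is a fixed $\tau$.

The last assertion of Proposition~\ref{p.connect} rules out the first alternative. So there are inequivalent primitive origamis $X_N$ and $X_N^*$ of type $\tau$ outside $\cE$. Take $\hat x$, $M$ and $\cU'$ from Proposition~\ref{p.connect}. By Proposition~\ref{p.exist}, for large $N$ both origamis are equivalent to good points of $\cU'$ congruent to $\hat x$ modulo $M$. Proposition~\ref{p.connect} then gives $X_N\sim X_N^*$, a contradiction.\qed

\end{document}
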